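\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathbb I}
\newcommand{\Da}{\mathfrak D_\alpha}
\newcommand{\Ma}{\mathcal M_\alpha}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The corona theorem in Dirichlet-type spaces]{The corona theorem and Pick interpolation in Dirichlet-type spaces on the polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Corona theorem, Dirichlet-type spaces, multipliers, Pick interpolation, interpolating sequences.}
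\subjclass[2020]{Primary: 32A37, 30H80. Secondary: 46E22, 47A57.}

\begin{abstract}
We prove the corona theorem for the multiplier algebra of the Dirichlet space of the polydisk, in every dimension and for finitely or infinitely many data. The proof applies to all Dirichlet-type spaces $\Da$ with $0<\alpha_i\le1$ and $\sum(1-\alpha_i)<1$.

The kernels of these spaces are not complete Pick kernels. We show that Pick's theorem nevertheless holds up to a constant, and that the interpolating sequences, for the space and for its multipliers, are exactly the weakly separated Carleson sequences. Restriction to the diagonal shows that the last two statements fail when $\sum(1-\alpha_i)>1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet-type spaces on the polydisk}
Fix $n\ge1$ and $\alpha=(\alpha_1,\dots,\alpha_n)\in(0,1]^n$. The \emph{Dirichlet-type space} $\Da$ consists of the holomorphic functions $f=\sum_k a_kz^k$ on $\DD^n$ for which
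\begin{equation}\label{norm}
\|f\|_\alpha^2=\sum_{k_1,\dots,k_n\ge0}(k_1+1)^{\alpha_1}\cdots(k_n+1)^{\alpha_n}|a_k|^2
\end{equation}
is finite. The \emph{Dirichlet space} is the case $\alpha=(1,\dots,1)$. If $E$ is a separable Hilbert space, with norm $|\cdot|$, then $\Da(E)$ denotes the corresponding space of $E$-valued functions. Throughout, we write
\[s_i=1-\alpha_i,\qquad |s|=s_1+\dots+s_n,\qquad [n]=\{1,\dots,n\}.\]
Constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $n$ and $\alpha$, except where a given sequence of points is involved.

We use two other descriptions of the norm. For $S\subset[n]$ let $\partial_S=\prod_{i\in S}\partial/\partial z_i$, and let $dA_s=\prod_i(1-|z_i|^2)^{s_i}dA(z_i)$, where $dA$ is area measure. Integrating monomials gives
\begin{equation}\label{intnorm}
\|f\|_\alpha^2\asymp\sum_{S\subset[n]}\int_{\DD^n}|\partial_Sf|^2\,dA_s .
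\end{equation}
Comparing Taylor coefficients shows that $\Da$ also has an equivalent norm with reproducing kernel $K(z,w)=\prod_ik_i(z_i,w_i)$, where
\[
k_i(z,w)=(1-z\bar w)^{-s_i}\ \text{ if }s_i>0,\qquad
k_i(z,w)=L+\log\frac1{1-z\bar w}\ \text{ if }s_i=0,
\]
and $L\ge2$ is a constant. In the first case $|\arg k_i|<s_i\pi/2$, and in the second $|\arg k_i|$ is uniformly small when $L$ is large. Hence, if $|s|<1$, we can and do choose $L$ so that
\begin{equation}\label{sector}
\re K(z,w)\gtrsim|K(z,w)|,\qquad z,w\in\DD^n .
\end{equation}

\subsection{Multipliers and the corona problem}
An $E$-valued function $\Phi$ is a \emph{multiplier}, written $\Phi\in\Ma(E)$, if $f\mapsto f\Phi$ is a bounded map from $\Da$ to $\Da(E)$. We denote the norm of this map by $\|\Phi\|_M$, and put $\Ma=\Ma(\CC)$. Multipliers are holomorphic and satisfy $|\Phi(z)|\le\|\Phi\|_M$. The \emph{corona problem} asks whether multipliers $f_1,\dots,f_m$ with $\sum|f_j|^2\ge\delta^2>0$ always generate $\Ma$ as an ideal. Equivalently, it asks whether $\DD^n$ is dense in the maximal ideal space of $\Ma$.

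Carleson \cite{Car62} solved the corresponding problem for $H^\infty(\DD)$. For Dirichlet-type spaces in the disk the answer is also positive.

\begin{thm}[\cite{Tol91,Xia98,Tre04,CSW11}]
Let $n=1$ and $0<\alpha\le1$. If $f_1,\dots,f_m\in\Ma$ and $\sum|f_j|^2\ge\delta^2>0$ on $\DD$, then $\sum f_jg_j=1$ for some $g_1,\dots,g_m\in\Ma$.
\end{thm}

Costea, Sawyer and Wick \cite{CSW11} extended this to the Dirichlet and Drury--Arveson spaces of the ball. They solve $\sum f_jg_j=h$ in the Hilbert space, and then pass to multipliers by the Toeplitz corona theorem for complete Pick kernels \cite{BTV01}. The Pick property also underlies the description of interpolating sequences by Aleman, Hartz, McCarthy and Richter \cite{AHMR19}, which extends the theorem of Bishop \cite{Bis94} and of Marshall and Sundberg \cite{MS94} for the Dirichlet space of the disk.

For $n\ge2$ this route is closed. The kernel $K$ is not a complete Pick kernel, since the coefficient of $z_1\bar w_1z_2\bar w_2$ in $1-K(0,0)/K$ is negative. On the polydisk, solutions in Hardy spaces are known \cite{TW05}, as are criteria for bounded solutions that involve whole families of kernels or weights \cite{AM99,Ama03,TW09}. For the Dirichlet space, Carleson measures and multipliers on the bidisk were described by Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS23}, who name corona-type problems and interpolating sequences among the reasons for studying such measures. Carleson measures were later characterized on the tridisk \cite{MPVZ20} and in all dimensions \cite{PP26}. As far as we know, the corona problem and the description of interpolating sequences have remained open for every $n\ge2$ and every $\alpha\in(0,1]^n$.

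\subsection{Overview of results}
Our starting point is an idea of B\'en\'eteau, Condori, Liaw, Seco and Sola \cite{BCLSS15}. They compare spaces on the bidisk with spaces on the disk by taking slices, restricting to the diagonal, or substituting $z_1z_2$, and they keep track of the resulting change of index. In this way they found that $1-z_1z_2$ is cyclic in $\mathfrak D_{(a,a)}$ exactly when $a\le1/2$.

The same comparison tells us where to expect a Pick theorem. Let $\Delta(z)\in\DD^n$ have $i$th coordinate $z$ if $s_i>0$, and $0$ otherwise. Then
\begin{equation}\label{diag}
K(\Delta(z),\Delta(w))=c\,(1-z\bar w)^{-|s|}
\end{equation}
for a constant $c>0$. When $|s|>1$ the diagonal carries a Bergman space, and Pick's theorem fails. When $|s|<1$ the kernel takes its values in a sector of the right half-plane on the diagonal, and by \eqref{sector} it does so on the whole polydisk. We show that this is enough. For $|s|<1$ we prove the following.
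\begin{itemize}
\item The corona theorem holds in $\Ma$, with bounds independent of the number of data (Theorem \ref{corona}).
\item Pick's condition for the single kernel $K$ gives an interpolating multiplier, with the loss of a constant factor (Corollary \ref{pick}).
\item A sequence is interpolating for $\Ma$, or for $\Da$, if and only if it is a weakly separated Carleson sequence (Theorem \ref{interp}).
\end{itemize}
This range contains the Dirichlet space in every dimension. For $\mathfrak D_{(a,a)}$ on the bidisk it is $1/2<a\le1$. Theorem \ref{sharp} shows that the last two statements are false when $|s|>1$. We do not settle the case $|s|=1$.

In Section \ref{majsec} we prove the main new estimate, which controls products of mixed derivatives by a function with positive real part. In Section \ref{liftsec} we use it to turn any bounded operator $T$ on $\Da$ into a multiplier, by averaging quotients $Th/h$. Section \ref{corsec} treats the corona problem and Section \ref{intsec} interpolating sequences.

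Several tools are borrowed. The dyadic model and the use of \eqref{sector} are as in \cite{AMPS23,MPVZ20}. Lemma \ref{factor} is a form of Lozanovskii's factorization \cite{Loz69}, with the variational proof of \cite{Gil81}. Fixed point theorems were used by Kislyakov and Rutsky \cite{KR13} to pass from $L^p$ to bounded solutions of corona problems, and minimax arguments by Amar \cite{Ama03} and by Trent and Wick \cite{TW09}. The Koszul complex method is H\"ormander's \cite{Hor67}, and the deduction of Theorem \ref{interp} follows \cite{AHMR19}.

\section{Majorants with positive real part}\label{majsec}

Differentiating a quotient produces products of derivatives taken in disjoint groups of variables. The following result supplies a denominator that controls all such products.

\begin{prop}\label{main}
Let $|s|<1$. There is a constant $C_0$ with the following property. For every $E$ and every $u\in\Da(E)$ with $\|u\|_\alpha\le2$, there is $h\in\Da$ such that
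\begin{equation}\label{gamma}
\|h\|_\alpha\le1,\qquad \re h\ge\frac1{C_0},\qquad
\int_{\DD^n}\frac{|\partial_{S_1}u|^2\cdots|\partial_{S_r}u|^2}{(\re h)^{2r-2}}\,dA_s\le C_0
\end{equation}
whenever $2\le r\le n+2$ and $S_1,\dots,S_r\subset[n]$ are pairwise disjoint, possibly empty, sets.
\end{prop}

\subsection{The dyadic model}
For a half-open dyadic arc $I\subset\TT$, of normalized length $|I|$, let
\[W_I=\{re^{i\theta}\colon e^{i\theta}\in I,\ |I|/2<1-r\le|I|\},\]
and let $W_I^*$ be the $|I|/4$-neighborhood of $W_I$. For a dyadic rectangle $Q=Q_1\times\dots\times Q_n$ put $W_Q=\prod W_{Q_i}$ and $W_Q^*=\prod W^*_{Q_i}$. The cells $W_Q$ partition $\DD^n$, and the sets $W_Q^*$ have bounded overlap. With
\[\ell_S(Q)=\prod_{i\in S}|Q_i|,\qquad \ell=\ell_{[n]},\qquad m(Q)=\prod_{i=1}^n|Q_i|^{s_i},\]
we have $A_s(W_Q)\asymp\ell(Q)^2m(Q)$. For holomorphic $v$, subharmonicity gives
\begin{equation}\label{subh}
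\ell(Q)^2m(Q)\sup_{W_Q}|v|^2\lesssim\int_{W_Q^*}|v|^2\,dA_s .
\end{equation}

Let $\cT_N$ be the finite set of dyadic rectangles whose sides all have length at least $2^{-N}$. No constant below depends on $N$. We give real functions on $\cT_N$ the inner product $\langle f,g\rangle=\sum_Qf(Q)g(Q)m(Q)$ and the norm $\|\cdot\|_m$. For $S\subset[n]$ define
\[\II_Sf(Q)=\sum\{f(R)\colon R\supset Q,\ R_i=Q_i\text{ for }i\notin S\},\qquad \II=\II_{[n]}.\]
Since $m$ is a product weight, for disjoint $A,B\subset[n]$ we have
\begin{equation}\label{commute}
\II_A\II_B=\II_{A\cup B},\qquad \II_A^*\II_B=\II_B\II_A^* .
\end{equation}
Also, if $p\ge0$ and $R\supset Q$, then $\II p(R)\le\II p(Q)$.

\subsection{Products of potentials}
All functions in this subsection are nonnegative functions on $\cT_N$.

\begin{lem}\label{factor}
Let $A\subset[n]$ and $\|f\|_m\le1$. There are $p$ and $\tau$ such that
\[f^2=\tau\cdot\II_Ap,\qquad \|p\|_m\le1,\qquad \|\II_A^*\tau\|_m\le1 .\]
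\end{lem}

\begin{proof}
Let $p$ maximize
\[\sum_{Q\colon f(Q)>0}f(Q)^2m(Q)\log\II_Ap(Q)\]
on the compact convex set $\{p\ge0,\ \|p\|_m\le1\}$. The maximum is finite, so $\II_Ap>0$ wherever $f>0$. Put $\tau=f^2/\II_Ap$ at these points and $\tau=0$ elsewhere. If $q$ lies in the same set, differentiation along the segment from $p$ to $q$ gives $\langle\tau,\II_A(q-p)\rangle\le0$. Hence
\[\langle\II_A^*\tau,q\rangle\le\langle\tau,\II_Ap\rangle=\|f\|_m^2\le1 .\]
Since $\II_A^*\tau\ge0$, the supremum over $q$ of the left side is $\|\II_A^*\tau\|_m$.
\end{proof}

\begin{lem}\label{product}
Let $2\le r\le n+2$, let $S_1,\dots,S_r\subset[n]$ be pairwise disjoint with union $S$, and let $\|f_j\|_m\lesssim1$. There are $p$ and $g$, with $\|p\|_m+\|g\|_m\lesssim1$, such that
\[\prod_{j=1}^r\II_{S_j^c}f_j\le(\II p)^{r-1}\,\II_{S^c}\,g .\]
\end{lem}

\begin{proof}
By scaling we may assume that $\|f_j\|_m\le1$.

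Suppose first that $r=2$ and that $A=S_1$ and $B=S_2$ are complementary. Use Lemma \ref{factor} to write $f_1^2=\tau_1\II_Ap_1$ and $f_2^2=\tau_2\II_Bp_2$. By the Cauchy--Schwarz inequality,
\[(\II_Bf_1)^2\le\II_B\tau_1\cdot\II p_1,\qquad(\II_Af_2)^2\le\II_A\tau_2\cdot\II p_2 .\]
Therefore
\begin{equation}\label{two}
\II_Bf_1\cdot\II_Af_2\le g\cdot\II p,\qquad g=(\II_B\tau_1\cdot\II_A\tau_2)^{1/2},\quad p=\tfrac12(p_1+p_2).
\end{equation}
Here $\|p\|_m\le1$, and by \eqref{commute},
\[\|g\|_m^2=\langle\II_B\tau_1,\II_A\tau_2\rangle=\langle\II_A^*\tau_1,\II_B^*\tau_2\rangle\le1 .\]

Next let $r=2$, with $Z=S^c$ arbitrary. For any $a,b\ge0$ we have
\begin{equation}\label{order}
\II_Za\cdot\II_Zb\le\sum_{Y\subset Z}\II_Z\big(\II_Ya\cdot\II_{Z\setminus Y}b\big).
\end{equation}
Indeed, the left side at $Q$ is a sum of terms $a(R)b(R')$ with $R,R'\supset Q$. For each $i$ the arcs $R_i$ and $R_i'$ are nested. If $Y=\{i\colon R_i\supsetneq R_i'\}$, then the term $a(R)b(R')$ occurs in the product $\II_Ya\cdot\II_{Z\setminus Y}b$ evaluated at $R\cap R'$.

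Apply \eqref{order} with $a=\II_{S_2}f_1$ and $b=\II_{S_1}f_2$. The sets $S_2\cup Y$ and $S_1\cup(Z\setminus Y)$ are complementary. So \eqref{two} gives $g_Y$ and $p_Y$, of norm at most $1$, with
\[\II_{S_1^c}f_1\cdot\II_{S_2^c}f_2\le\sum_{Y\subset Z}\II_Z(g_Y\cdot\II p_Y)\le\sum_{Y\subset Z}\II p_Y\cdot\II_Zg_Y .\]
The last step uses the monotonicity of $\II p_Y$. We take $p=\sum p_Y$ and $g=\sum g_Y$.

For $r>2$, apply the case $r=2$ repeatedly, absorbing one factor at a time, and add up the functions $p$ that arise.
\end{proof}

\subsection{Holomorphic majorants}
The next lemma is the only place where \eqref{sector} is used directly.

\begin{lem}\label{majorant}
Let $|s|<1$ and let $p\ge0$ on $\cT_N$. There is $h\in\Da$ with $\|h\|_\alpha\lesssim\|p\|_m$ and $\re h\ge0$ on $\DD^n$, such that $\re h\ge\II p(Q)$ on $W_Q^*$ for every $Q\in\cT_N$.
\end{lem}

\begin{proof}
Let $q$ be the point nearest to $p$ in the closed cone $\{\II^*\rho\colon\rho\ge0\}$. Then $\|q\|_m\le\|p\|_m$, and $\langle p-q,\II^*\rho\rangle\le0$ for all $\rho\ge0$. Thus $\II p\le\II q$. By the form of $\II^*$, there is $\nu\ge0$ on $\cT_N$ such that
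\[q(R)=\frac{\nu[R]}{m(R)},\qquad\text{where }\nu[R]=\sum_{Q\subset R}\nu(Q).\]

Write $R\sim R'$ if $|R_i|=|R_i'|\ge\dist(R_i,R_i')$ for every $i$, distances on $\TT$ being normalized like lengths. We claim that for $z\in W_Q^*$ and $z'\in W_{Q'}$,
\begin{equation}\label{kernel}
\sum_{R\supset Q\cup Q'}\frac1{m(R)}\lesssim|K(z,z')|\lesssim\sum_{\substack{R\supset Q,\ R'\supset Q'\\R\sim R'}}\frac1{m(R)} .
\end{equation}
All three expressions are products over the coordinates. Fix $i$, and let $2^{-j_0}$ be the least dyadic number that is at least $\max(|Q_i|,|Q_i'|,\dist(Q_i,Q_i'))$. Then $|1-z_i\bar z_i'|\asymp2^{-j_0}$, and so $|k_i(z_i,z_i')|\asymp\sum_{j=0}^{j_0}2^{js_i}$. An arc containing both $Q_i$ and $Q_i'$ has length at least $2^{-j_0}$. For each $j\le j_0$, the ancestors of $Q_i$ and $Q_i'$ of length $2^{-j}$ are within distance $2^{-j}$ of each other. This proves \eqref{kernel}.

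Choose points $z_Q\in W_Q$ and put $h_0=\sum_Q\nu(Q)K(\cdot,z_Q)$. By \eqref{sector}, $\re h_0\ge0$. By \eqref{sector} and \eqref{kernel}, on $W_Q^*$ we have
\[\re h_0\gtrsim\sum_{R\supset Q}\frac{\nu[R]}{m(R)}=\II q(Q)\ge\II p(Q).\]
Each $R$ is related to at most $5^n$ rectangles $R'$, and these have $m(R')=m(R)$. Hence
\[\|h_0\|_\alpha^2\lesssim\sum_{Q,Q'}\nu(Q)\nu(Q')|K(z_Q,z_{Q'})|
\lesssim\sum_{R\sim R'}\frac{\nu[R]\nu[R']}{m(R)}\le5^n\|q\|_m^2 .\]
A constant multiple of $h_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
On $\cT_N$ define
\[f(Q)=\ell(Q)\sum_{S\subset[n]}\sup_{W_Q}|\partial_Su| .\]
By \eqref{subh} and \eqref{intnorm}, $\|f\|_m\lesssim1$. If $v$ is holomorphic in $\DD$ and $z\in W_I$, then integration along the radius to $z$ gives
\[|v(z)|\le\sum_{J\supset I}|J|\Big(\sup_{W_J}|v|+\sup_{W_J}|v'|\Big).\]
Applying this in each variable outside $S'$, we obtain
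\begin{equation}\label{radial}
\ell_{S'}(Q)\sup_{W_Q}|\partial_Su|\le\II_{(S')^c}f(Q),\qquad S\subset S'\subset[n].
\end{equation}

Let $S_1,\dots,S_r$ be as in the proposition. Enlarge $S_1$ to a set $S_1'$ so that $S_1',S_2,\dots,S_r$ partition $[n]$. By \eqref{radial} and Lemma \ref{product}, there are $p$ and $g$ of bounded norm such that
\[\ell(Q)\prod_{j=1}^r\sup_{W_Q}|\partial_{S_j}u|\le(\II p(Q))^{r-1}g(Q),\qquad Q\in\cT_N .\]
There are finitely many families $S_1,\dots,S_r$, so by summing we may use one $p$ for all of them. Let $h_N$ be $1$ plus the function that Lemma \ref{majorant} provides for this $p$. Then $\|h_N\|_\alpha\lesssim1$, $\re h_N\ge1$, and
\[\sum_{Q\in\cT_N}\int_{W_Q}\frac{\prod_j|\partial_{S_j}u|^2}{(\re h_N)^{2r-2}}\,dA_s\lesssim\|g\|_m^2\lesssim1 .\]
A subsequence of $(h_N)$ converges weakly, hence pointwise. By Fatou's lemma its limit satisfies the same bounds, with the integral taken over $\DD^n$. Dividing this limit by a suitable constant gives \eqref{gamma}.
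\end{proof}

\section{From operators to multipliers}\label{liftsec}

The next theorem takes the place of commutant lifting. The operator in it is not assumed to commute with anything.

\begin{thm}\label{lift}
Let $|s|<1$, and let $T\colon\Da\to\Da(E)$ be bounded and linear. Let $\cK$ be a convex set of $E$-valued holomorphic functions on $\DD^n$, closed under pointwise weak limits that are holomorphic. Suppose that $Th/h\in\cK$ for every zero-free $h\in\Da$. Then $\cK$ contains a multiplier $\Phi$ with $\|\Phi\|_M\lesssim\|T\|$.
\end{thm}

We first treat finitely many test functions at a time.

\begin{lem}\label{fixed}
Let $|s|<1$ and $\|T\|\le1$. There is a constant $C_1=C_1(n,\alpha)$ such that, for any $f_1,\dots,f_k\in\Da$, some zero-free $h\in\Da$ satisfies
\[\sum_{j=1}^k\Big\|f_j\frac{Th}h\Big\|_\alpha^2\le C_1\sum_{j=1}^k\|f_j\|_\alpha^2 .\]
\end{lem}

\begin{proof}
Put $f=(f_1,\dots,f_k)$ and assume that $\|f\|_\alpha=1$. Let $\mathcal B$ be the closed unit ball of $\Da$ with the weak topology, which is compact and metrizable. For $g\in\mathcal B$, the function
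\[u_g=(g,Tg,f)\in\Da(\CC\oplus E\oplus\CC^k)\]
has norm less than $2$. Let $\Gamma(g)\subset\mathcal B$ be the set of all $h$ that satisfy \eqref{gamma} with $u=u_g$. This set is nonempty by Proposition \ref{main}. It is convex, because $x\mapsto x^{2-2r}$ is convex for $x>0$.

The graph of $\Gamma$ is closed. To see this, let $g_\nu\to g$ and $h_\nu\to h$ weakly, with $h_\nu\in\Gamma(g_\nu)$. Then $h_\nu\to h$ pointwise. Also $u_{g_\nu}\to u_g$ weakly, so $|\partial_Su_g|\le\liminf|\partial_Su_{g_\nu}|$ at every point. Fatou's lemma now gives $h\in\Gamma(g)$.

By the Kakutani--Fan--Glicksberg theorem \cite{Fan52}, a set-valued map with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. So there is $h$ with $h\in\Gamma(h)$, and this $h$ is zero-free.

For $S\subset[n]$, the derivative $\partial_S(f\otimes Th/h)$ is a linear combination, with fixed coefficients, of terms
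\[\frac{(\partial_{S_1}f\otimes\partial_{S_2}Th)\,\partial_{S_3}h\cdots\partial_{S_r}h}{h^{r-1}},\qquad 2\le r\le n+2,\]
in which the sets $S_j$ are pairwise disjoint. The norm of such a term is at most $\prod_j|\partial_{S_j}u_h|/(\re h)^{r-1}$. The lemma follows from \eqref{gamma} and \eqref{intnorm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
We may assume that $\|T\|=1$. The set
\[\cK_0=\{\Phi\in\cK\cap\Da(E)\colon\|\Phi\|_\alpha^2\le2C_1\}\]
is convex and weakly compact. Let $f_1,\dots,f_k$ be polynomials of norm $1$, and let $t_j\ge0$ with $\sum t_j=1$. Lemma \ref{fixed}, applied to $1,\sqrt{t_1}f_1,\dots,\sqrt{t_k}f_k$, gives $\Phi\in\cK_0$ with $\sum t_j\|f_j\Phi\|_\alpha^2\le2C_1$.

This sum is linear in $t$. As a function of $\Phi\in\cK_0$ it is finite, convex and weakly lower semicontinuous. By the minimax theorem \cite{Fan53}, a single $\Phi\in\cK_0$ satisfies $\|f_j\Phi\|_\alpha^2\le2C_1$ for all $j$. By compactness, some $\Phi\in\cK_0$ satisfies this inequality for every polynomial of norm $1$. Since polynomials are dense, $\|\Phi\|_M^2\le2C_1$.
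\end{proof}

\begin{cor}\label{pick}
Let $|s|<1$, let $\Lambda\subset\DD^n$, and let $w\colon\Lambda\to\CC$. If the kernel
\begin{equation}\label{pickmatrix}
\big(1-w(\lambda)\overline{w(\mu)}\big)K(\lambda,\mu),\qquad\lambda,\mu\in\Lambda,
\end{equation}
is positive semidefinite, then there is $\varphi\in\Ma$ with $\varphi|_\Lambda=w$ and $\|\varphi\|_M\le C(n,\alpha)$.
\end{cor}

\begin{proof}
Give $\Da$ the norm with kernel $K$. The hypothesis says that multiplication by $w$ is a contraction on the restriction space $\Da|_\Lambda$. Let $Th$ be the extension of least norm of $w\cdot h|_\Lambda$. Then $T$ is a linear contraction, and we apply Theorem \ref{lift} with $\cK=\{\varphi\colon\varphi|_\Lambda=w\}$.
\end{proof}

\section{The corona theorem}\label{corsec}

\begin{thm}\label{corona}
Let $|s|<1$. Suppose that $F=(f_j)\in\Ma(\ell^2)$ satisfies $\|F\|_M\le1$ and
\[\sum_j|f_j(z)|^2\ge\delta^2>0,\qquad z\in\DD^n .\]
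Then there is $G=(g_j)\in\Ma(\ell^2)$ such that
\[\sum_jf_jg_j=1\qquad\text{and}\qquad\|G\|_M\le C(n,\alpha)\,\delta^{-2(n+1)^2}.\]
In particular, $\DD^n$ is dense in the maximal ideal space of $\Ma$.
\end{thm}

In view of Theorem \ref{lift}, it is enough to solve $\sum f_jg_j=h$ in $\Da(\ell^2)$ by a bounded linear operator. For this we need multipliers to act on functions that are not holomorphic.

\subsection{Multipliers on mixed Sobolev spaces}
A \emph{derivative of type} $S$ is an operator $X=\prod_{i\in S}X_i$, where each $X_i$ is $\partial/\partial z_i$ or $\partial/\partial\bar z_i$. For $P\subset[n]$, let $\cW_P$ be the space of functions whose distributional derivatives of all types $S\subset P$ lie in $L^2(A_s)$. Its squared norm is the sum of the squared $L^2(A_s)$ norms of these derivatives. We write $\cW_P(E)$ for the $E$-valued version.

Let $L_i=L^2(\DD,(1-|z|^2)^{s_i}dA)$, and let $H_i$ be the space of $u\in L_i$ with $\nabla u\in L_i$. Expanding in an orthonormal basis, one variable at a time, identifies $\cW_P$ with the Hilbert tensor product of the spaces $H_i$, $i\in P$, and $L_i$, $i\notin P$. By \eqref{intnorm}, $\Da$ is the space of holomorphic elements of $\cW_{[n]}$.

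\begin{lem}\label{leibniz}
Let $|s|<1$, and let $\Phi\in\Ma(E)$ with $\|\Phi\|_M\le1$. For $R\subset[n]$ and $u\in\cW_R$,
\[\int_{\DD^n}|\partial_R\Phi|^2|u|^2\,dA_s\lesssim\|u\|_{\cW_R}^2 .\]
\end{lem}

\begin{proof}
The case $R=\varnothing$ holds because $|\Phi|\le1$. We use induction on $n$. Suppose that $\varnothing\ne R\ne[n]$. Since the norm \eqref{norm} is a tensor product norm, each slice of $\Phi$ obtained by fixing the variables outside $R$ is a multiplier, of norm at most $1$, of the Dirichlet-type space with indices $(\alpha_i)_{i\in R}$. We apply the induction hypothesis to the slices and integrate in the remaining variables.

Now let $R=[n]$. For $h\in\Da$,
\[h\,\partial_{[n]}\Phi=\partial_{[n]}(h\Phi)-\sum_{S\ne[n]}\partial_{S^c}h\;\partial_S\Phi ,\]
and $\partial_{S^c}h\in\cW_S$. The cases already proved therefore give
\[\int_{\DD^n}|\partial_{[n]}\Phi|^2|h|^2\,dA_s\lesssim\|h\|_\alpha^2 .\]
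Apply this to the function $h$ of Lemma \ref{majorant}. Using \eqref{subh} and bounded overlap, we find that for every $p\ge0$ on $\cT_N$,
\begin{equation}\label{treecarl}
\sum_{Q\in\cT_N}\ell(Q)^2m(Q)\sup_{W_Q}|\partial_{[n]}\Phi|^2\,(\II p(Q))^2\lesssim\|p\|_m^2 .
\end{equation}

Write $[v]_Q$ for the root mean square of $|v|$ over $W_Q$. In one variable, we apply Poincar\'e's inequality on each cell $W_J$ and on the union of each cell with its parent. Telescoping the mean values from $W_I$ up to $W_\TT$ gives
\[[v]_I\lesssim\sum_{J\supset I}|J|\big([v]_J+[\nabla v]_J\big).\]
This also holds for functions with values in a Hilbert space, so it can be applied in each variable in turn. For $u\in\cW_{[n]}$ we obtain
\[[u]_Q\lesssim\II p(Q),\qquad p(Q)=\ell(Q)\sum_X[Xu]_Q ,\]
where $X$ runs over the derivatives of all types. Here $\|p\|_m\lesssim\|u\|_{\cW_{[n]}}$. Insert this $p$ in \eqref{treecarl} and let $N\to\infty$.
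\end{proof}

\begin{lem}\label{act}
Let $|s|<1$ and $P\subset[n]$, and let $\Phi\in\Ma(E)$ with $\|\Phi\|_M\le1$.
\begin{enumerate}
\item[(a)] Let $\Theta\colon E\to B(E_1,E_2)$ be a linear or conjugate-linear contraction. Then multiplication by $\Theta(\Phi(z))$ maps $\cW_P(E_1)$ to $\cW_P(E_2)$ with norm $\lesssim1$.
\item[(b)] If $|\Phi|\ge\delta>0$, then multiplication by $|\Phi|^{-2}$ on $\cW_P$ has norm $\lesssim\delta^{-2n-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
A derivative of type $R$ of $\Theta(\Phi)$ has operator norm at most $|\partial_R\Phi|$. If $R\subset S\subset P$, then derivatives of type $S\setminus R$ map $\cW_P$ boundedly into $\cW_R$. Lemma \ref{leibniz} extends to vector-valued $u$ by summing over coordinates. So (a) follows from the Leibniz rule.

For (b), put $g=|\Phi|^2$. Multiplication by $g$ is the composition of $u\mapsto u\Phi$ and $v\mapsto\langle v,\Phi\rangle$, so it is bounded on $\cW_P$ by (a). The function $(1-g/g(z_0))^{n+1}$ vanishes to order $n+1$ at $z_0$. Multiply it by $u/g$, apply a derivative $X$ of order at most $n$, and evaluate at $z_0$. This gives
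\[X(u/g)=\sum_{k=1}^{n+1}(-1)^{k-1}\binom{n+1}{k}g^{-k}X(g^{k-1}u).\]
This is an identity between differential operators with smooth coefficients, so it holds for all $u\in\cW_P$. Since $\delta^2\le g\le1$, part (b) follows.
\end{proof}

\subsection{The $\dbar$-equation}
Let $\Omega^q(E)$ be the Hilbert space of $(0,q)$-forms
\[\sum_{|P|=q}u_P\,d\bar z_P,\qquad u_P\in\cW_{P^c}(E).\]
The operator $\dbar\colon\Omega^q(E)\to\Omega^{q+1}(E)$ is bounded, and its kernel for $q=0$ is $\Da(E)$.

\begin{lem}\label{dbar}
For $q\ge1$ there is a linear operator $\mathcal S\colon\Omega^q(E)\to\Omega^{q-1}(E)$, of norm $\lesssim1$, such that $\dbar\mathcal S\omega=\omega$ whenever $\dbar\omega=0$.
\end{lem}

\begin{proof}
For $v\in L_i$, extended by zero to $\CC$, let $\mathcal C_iv$ be the restriction to $\DD$ of the Cauchy transform $(\pi z)^{-1}*v$. Its $\bar z$-derivative is $v$, and its $z$-derivative is the Beurling transform of $v$. The function itself is dominated on $\DD$ by a multiple of the Hardy--Littlewood maximal function of $v$. Since $0\le s_i<1$, the weight $|1-|z||^{s_i}$ belongs to the Muckenhoupt class $A_2(\CC)$. The maximal operator and the Beurling transform are bounded on $L^2$ of such a weight \cite[Chapter 7]{Duo01}. Hence $\mathcal C_i\colon L_i\to H_i$ is bounded.

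On forms, let $d_i=d\bar z_i\wedge\partial/\partial\bar z_i$. Let $c_i$ be contraction with $\partial/\partial\bar z_i$, followed by $\mathcal C_i$ in the $i$th variable. For $j\ne i$, the operators $d_j$ and $c_i$ anticommute. Therefore
\[\pi_i:=I-d_ic_i-c_id_i=I-\dbar c_i-c_i\dbar .\]
The operator $\pi_i$ commutes with $\dbar$, preserves each component of a form, and annihilates the components that contain $d\bar z_i$. With $\mathcal S=\sum_i\pi_1\cdots\pi_{i-1}c_i$ we get
\[\dbar\mathcal S+\mathcal S\dbar=I-\pi_1\cdots\pi_n ,\]
and $\pi_1\cdots\pi_n$ vanishes on forms of positive degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corona}]
Let $\Lambda^k$ be the $k$th exterior power of $\ell^2$, normed so that exterior multiplication by a vector $v$ has norm at most $|v|$, with the wedge products of distinct basis vectors orthonormal. Let $\iota(z)$ be the adjoint of exterior multiplication by $\overline{F(z)}$, and let $\gamma(z)$ be exterior multiplication by $\overline{F(z)}/|F(z)|^2$. Then
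\[\iota^2=0,\qquad\iota\gamma+\gamma\iota=I,\qquad\iota v=\sum_jf_jv_j\quad(v\in\Lambda^1).\]
We let $\iota$ and $\gamma$ act on the coefficients of forms. Since $\iota$ is holomorphic, it commutes with $\dbar$. By Lemma \ref{act}, on the spaces $\Omega^q(\Lambda^k)$ we have $\|\iota\|\lesssim1$ and $\|\gamma\|\lesssim\delta^{-2n-2}$.

Given $h\in\Da$, define $a_q\in\Omega^q(\Lambda^{q+1})$, for $0\le q\le n$, by
\[a_0=\gamma h,\qquad a_{q+1}=\gamma\dbar a_q .\]
Then $\iota a_0=h$, and we claim that $\iota a_{q+1}=\dbar a_q$. By induction $\iota a_q$ is $\dbar$-closed, so $\iota\dbar a_q=0$. Hence $\iota a_{q+1}=(I-\gamma\iota)\dbar a_q=\dbar a_q$, as claimed.

Now put $b_n=a_n$, which is $\dbar$-closed because it has top degree. For $q=n-1,\dots,0$ put
\[b_q=a_q-\iota\mathcal Sb_{q+1}.\]
We have $\iota b_q=\iota a_q$. If $b_{q+1}$ is $\dbar$-closed, then
\[\dbar b_q=\dbar a_q-\iota b_{q+1}=\dbar a_q-\iota a_{q+1}=0 .\]
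Consequently $b_0\in\Da(\ell^2)$ and $\iota b_0=h$.

The map $T\colon h\mapsto b_0$ is linear. Each of its terms involves $\gamma$ at most $n+1$ times, so $\|T\|\lesssim\delta^{-2(n+1)^2}$. For zero-free $h$, the quotient $Th/h$ belongs to the set $\cK$ of holomorphic $\ell^2$-valued functions $G$ with $\sum f_jg_j=1$. Theorem \ref{lift} completes the proof.
\end{proof}

\section{Interpolating sequences and the diagonal}\label{intsec}

In this section $\Da$ carries the norm with kernel $K$. For a sequence $(\lambda_j)$ in $\DD^n$, let $\hat K_j=K(\cdot,\lambda_j)/K(\lambda_j,\lambda_j)^{1/2}$. The sequence is a \emph{Carleson sequence} if
\[\sum_j\frac{|h(\lambda_j)|^2}{K(\lambda_j,\lambda_j)}\lesssim\|h\|_\alpha^2,\qquad h\in\Da .\]
It is \emph{weakly separated} if $\sup_{j\ne l}|\langle\hat K_j,\hat K_l\rangle|<1$. For the Dirichlet space, the Carleson condition can be checked by the criteria of \cite{AMPS23,MPVZ20,PP26}.

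\subsection{The characterization}

\begin{thm}\label{interp}
Let $|s|<1$. The following conditions on a sequence $(\lambda_j)$ are equivalent.
\begin{enumerate}
\item[(i)] The map $\varphi\mapsto(\varphi(\lambda_j))$ takes $\Ma$ onto $\ell^\infty$.
\item[(ii)] The map $h\mapsto(h(\lambda_j)/K(\lambda_j,\lambda_j)^{1/2})$ takes $\Da$ into and onto $\ell^2$. Equivalently, $(\hat K_j)$ is a Riesz sequence.
\item[(iii)] The sequence is a weakly separated Carleson sequence.
\end{enumerate}
\end{thm}

\begin{proof}
If (i) holds, the open mapping theorem and the adjoints of multipliers show that the maps $\hat K_j\mapsto\pm\hat K_j$ are uniformly bounded. Averaging over signs gives (ii). It is immediate that (ii) implies (iii). For the remaining implication we make two observations.

First, a sequence satisfying (ii) admits $\theta=(\theta_j)\in\Ma(\ell^2)$ with $\theta_j(\lambda_l)=\delta_{jl}$. Indeed, there are $e_j\in\Da$ with $e_j(\lambda_l)=\delta_{jl}$ and $\|e_j\|_\alpha^2\lesssim1/K(\lambda_j,\lambda_j)$. The operator $Th=(h(\lambda_j)e_j)_j$ is therefore bounded from $\Da$ to $\Da(\ell^2)$. For zero-free $h$, the value of $Th/h$ at $\lambda_l$ is the $l$th basis vector, and Theorem \ref{lift} provides $\theta$.

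Second, for $\theta\in\Ma(\ell^2)$ and $\psi_j\in\Ma$,
\begin{equation}\label{rowcol}
\Big\|\sum_j\theta_j^2\psi_j\Big\|_M\lesssim\|\theta\|_M^2\sup_j\|\psi_j\|_M .
\end{equation}
This is because the operator is the composition of the column $\theta$, the diagonal operator $(\psi_j)$, and the row $(u_j)\mapsto\sum\theta_ju_j$. The row is bounded by Lemma \ref{act}(a).

Assume (iii). By the theorem of Marcus, Spielman and Srivastava \cite{MSS15}, in the form given in \cite{CCLV05}, a Bessel sequence of unit vectors is a finite union of Riesz sequences. So our sequence splits into finitely many subsequences that satisfy (ii). Since (i) implies (ii), it suffices by induction to prove (i) for the union of two disjoint subsequences $(\lambda_j')$ and $(\lambda_l'')$ that satisfy (ii), the second of which may be empty. Let $\theta'$ and $\theta''$ be the corresponding multipliers.

By weak separation and Corollary \ref{pick} for two points, there are multipliers $\psi_{jl}$, uniformly bounded in norm, with $\psi_{jl}(\lambda_j')=0$ and $\psi_{jl}(\lambda_l'')=1$. By \eqref{rowcol}, the multipliers
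\[\omega_j=1-\sum_l(\theta_l'')^2\psi_{jl}\]
are uniformly bounded in norm. Moreover $\omega_j(\lambda_j')=1$, and $\omega_j$ vanishes on the second subsequence. For $(a_j)\in\ell^\infty$, the multiplier $\sum_ja_j(\theta_j')^2\omega_j$ thus equals $a_j$ at $\lambda_j'$ and vanishes at every $\lambda_l''$. Exchanging the two subsequences and adding, we obtain (i).
\end{proof}

\subsection{Sharpness}
We now return to the diagonal. The mechanism below is the one that is familiar for the Hardy space of the bidisk; compare \cite{BCL87}.

\begin{thm}\label{sharp}
Let $|s|>1$. Then \textup{(iii)} does not imply \textup{(ii)}, and \textup{(ii)} does not imply \textup{(i)}. Moreover, there are data for which \eqref{pickmatrix} is positive semidefinite but which no bounded holomorphic function interpolates.
\end{thm}

\begin{proof}
Conditions (ii), (iii) and \eqref{pickmatrix} depend only on the values of $K$ on the sequence. By \eqref{diag}, they hold for $(\Delta(z_j))$ exactly when they hold for $(z_j)$ in the Bergman space of the disk with weight $(1-|z|^2)^{|s|-2}$.

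For $a>1$ and $b>0$, let $(z_j)$ be the image in $\DD$, under the Cayley transform, of the lattice $\{a^k(bl+i)\colon k,l\in\mathbb Z\}$. It is separated in the hyperbolic metric, so it satisfies (iii). It is not a Blaschke sequence. By Seip's theorem \cite{Sei93}, it satisfies (ii) if and only if its density $2\pi/(b\log a)$ is less than $(|s|-1)/2$.

A lattice of large density therefore satisfies (iii) but not (ii). A lattice of small density satisfies (ii), and then \eqref{pickmatrix} is positive semidefinite for the values $(\varepsilon,0,0,\dots)$ when $\varepsilon>0$ is small. If a bounded holomorphic $\varphi$ took these values, then $\varphi\circ\Delta$ would be a nonzero bounded function on $\DD$ whose zeros violate the Blaschke condition. This is impossible, and in particular (i) fails.
\end{proof}

\section{Concluding remarks and open problems}

Our results leave out the value $|s|=1$, which includes the space $\mathfrak D_{(1/2,1/2)}$ on the bidisk. There the diagonal carries the Hardy space and presents no obstruction, but \eqref{sector} fails.

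\begin{prob}
Do Corollary \ref{pick} and Theorem \ref{interp} hold when $|s|=1$?
\end{prob}

Theorem \ref{sharp} shows that Theorem \ref{lift} is false for $|s|>1$. It does not give a counterexample to the corona theorem, and our arguments say nothing about $H^\infty(\DD^n)$.

\begin{prob}
Is $\DD^n$ dense in the maximal ideal space of $\Ma$ for every $\alpha\in(0,1]^n$?
\end{prob}

Finally, the proof of Theorem \ref{lift} divides by a scalar function. It produces column multipliers, but not general matrix-valued ones.

\begin{prob}
For $|s|<1$, does Corollary \ref{pick} hold for matrix-valued data, with a constant independent of the size of the matrices?
\end{prob}

\begin{thebibliography}{BCLSS15}

\bibitem[AM99]{AM99} J. Agler and J. E. McCarthy, \emph{Nevanlinna--Pick interpolation on the bidisk}, J. Reine Angew. Math. 506 (1999).

\bibitem[AHMR19]{AHMR19} A. Aleman, M. Hartz, J. E. McCarthy and S. Richter, \emph{Interpolating sequences in spaces with the complete Pick property}, Int. Math. Res. Not. (2019).

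\bibitem[Ama03]{Ama03} E. Amar, \emph{On the To\"eplitz corona problem}, Publ. Mat. 47 (2003).

\bibitem[AMPS23]{AMPS23} N. Arcozzi, P. Mozolyako, K.-M. Perfekt and G. Sarfatti, \emph{Bi-parameter potential theory and Carleson measures for the Dirichlet space on the bidisc}, Discrete Anal. (2023), Paper No. 22.

\bibitem[BTV01]{BTV01} J. A. Ball, T. T. Trent and V. Vinnikov, \emph{Interpolation and commutant lifting for multipliers on reproducing kernel Hilbert spaces}, Oper. Theory Adv. Appl. 122 (2001).

\bibitem[BCLSS15]{BCLSS15} C. B\'en\'eteau, A. A. Condori, C. Liaw, D. Seco and A. A. Sola, \emph{Cyclicity in Dirichlet-type spaces and extremal polynomials II: functions on the bidisk}, Pacific J. Math. 276 (2015).

\bibitem[BCL87]{BCL87} B. Berndtsson, S.-Y. A. Chang and K.-C. Lin, \emph{Interpolating sequences in the polydisc}, Trans. Amer. Math. Soc. 302 (1987).

\bibitem[Bis94]{Bis94} C. J. Bishop, \emph{Interpolating sequences for the Dirichlet space and its multipliers}, preprint, 1994.

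\bibitem[Car62]{Car62} L. Carleson, \emph{Interpolations by bounded analytic functions and the corona problem}, Ann. of Math. 76 (1962).

\bibitem[CCLV05]{CCLV05} P. G. Casazza, O. Christensen, A. M. Lindner and R. Vershynin, \emph{Frames and the Feichtinger conjecture}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[CSW11]{CSW11} \c S. Costea, E. T. Sawyer and B. D. Wick, \emph{The corona theorem for the Drury--Arveson Hardy space and other holomorphic Besov--Sobolev spaces on the unit ball in $\CC^n$}, Anal. PDE 4 (2011).

\bibitem[Duo01]{Duo01} J. Duoandikoetxea, \emph{Fourier Analysis}, Amer. Math. Soc., 2001.

\bibitem[Fan52]{Fan52} K. Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. 38 (1952).

\bibitem[Fan53]{Fan53} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953).

\bibitem[Gil81]{Gil81} T. A. Gillespie, \emph{Factorization in Banach function spaces}, Indag. Math. 43 (1981).

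\bibitem[H\"or67]{Hor67} L. H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[KR13]{KR13} S. V. Kislyakov and D. V. Rutsky, \emph{Some remarks to the corona theorem}, St. Petersburg Math. J. 24 (2013).

\bibitem[Loz69]{Loz69} G. Ya. Lozanovskii, \emph{On some Banach lattices}, Siberian Math. J. 10 (1969).

\bibitem[MSS15]{MSS15} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).

\bibitem[MS94]{MS94} D. E. Marshall and C. Sundberg, \emph{Interpolating sequences for the multipliers of the Dirichlet space}, preprint, 1994.

\bibitem[MPVZ20]{MPVZ20} P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Carleson embedding on tri-tree and on tri-disc}, arXiv:2001.02373.

\bibitem[PP26]{PP26} M. Paparizos and G. Psaromiligkos, \emph{Weighted Carleson embedding on product of trees in general dimension}, arXiv:2611.29082.

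\bibitem[Sei93]{Sei93} K. Seip, \emph{Beurling type density theorems in the unit disk}, Invent. Math. 113 (1993).

\bibitem[Tol91]{Tol91} V. A. Tolokonnikov, \emph{The corona theorem in algebras of bounded analytic functions}, Amer. Math. Soc. Transl. 149 (1991).

\bibitem[TW05]{TW05} S. Treil and B. D. Wick, \emph{The matrix-valued $H^p$ corona problem in the disk and polydisk}, J. Funct. Anal. 226 (2005).

\bibitem[Tre04]{Tre04} T. T. Trent, \emph{A corona theorem for multipliers on Dirichlet space}, Integral Equations Operator Theory 49 (2004).

\bibitem[TW09]{TW09} T. T. Trent and B. D. Wick, \emph{Toeplitz corona theorems for the polydisk and the unit ball}, Complex Anal. Oper. Theory 3 (2009).

\bibitem[Xia98]{Xia98} J. Xiao, \emph{The $\dbar$-problem for multipliers of the Sobolev space}, Manuscripta Math. 97 (1998).

\end{thebibliography}

\end{document}
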